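\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\operatorname{Err}}

\title{The Coulomb glass in three dimensions.\\ Efros' hard gap at strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Coulomb glass is a lattice gas of electrons with Coulomb repulsion and independent random site energies. The Efros--Shklovskii law assigns to its ground state a universal density of single-particle energies, quadratic at the Fermi level. Efros predicted in 1976 that in three dimensions the true density is exponentially smaller.

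For Gaussian site energies, we prove a stretched-exponential upper bound in the scaling limit of strong disorder, with the infinite-volume limit taken first. In particular, the universal quadratic law fails for the ground state. The bound holds at finite disorder, uniformly in the volume, up to a polynomially small error.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

In a disordered insulator the electrons are localised and their repulsion is long-ranged. This depletes the single-particle density of states near the Fermi level, an effect known as the Coulomb gap \cite{Pollak,ES}. This article concerns the shape of the gap in three dimensions. See \cite{MW} for a review of the physical background.

\subsection{The Coulomb glass}

We use the lattice model of Efros \cite{Efros} at half filling. Let $\Lambda=\{1,\dots,L\}^3$ and $N=L^3$. Each site carries a net charge $q_x\in\{-\frac12,\frac12\}$, and the energy is
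\begin{equation}
H(q)=\sum_{x\in\Lambda}\varphi_xq_x+\frac12\sum_{x,y\in\Lambda}Q_{xy}q_xq_y,
\qquad Q_{xy}=\frac{1_{x\ne y}}{|x-y|}.
\end{equation}
The $\varphi_x$ are independent Gaussian variables with density $W^{-1}e^{-\pi t^2/W^2}$. Thus $W$ is the strength of the disorder, and $1/W$ is the density of states at the Fermi level without interaction. The minimiser $q=q(\varphi)$ is almost surely unique. Its \emph{single-particle energies} are
\begin{equation}
\eps_x=\varphi_x+(Qq)_x ,
\end{equation}
and the \emph{density of states} $g_{L,W}$ is the density of the measure $N^{-1}\sum_x\P(\eps_x\in\cdot\,)$.

Stability against the hop of one electron led Efros and Shklovskii \cite{ES,Efros} to the law
\begin{equation}\label{e:ES}
g(\eps)\approx\frac3\pi\eps^2\qquad\text{for }|\eps|\ll\Delta:=W^{-1/2},
\end{equation}
in which the disorder does not appear. Its natural regime is $W\gg1$, where the length $1/\Delta$ associated with the gap is much larger than the lattice spacing.

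The ground state is also stable against moves of several electrons. Efros \cite{Efros} argued that an added electron polarises compact electron--hole pairs of low energy, and that this changes \eqref{e:ES} into $Wg(\eps)\approx\exp(-c\sqrt{\Delta/|\eps|})$. A refined argument \cite{BSE} replaces the square root by the first power, up to a logarithm. This prediction is often called the hard gap. It has not been seen in simulations, and \cite{ESS} discusses possible reasons. Mean-field theory gives a quadratic gap \cite{MP}.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for all $W\ge1$, all $L\ge W$ and almost all $\eps\in\R$,
\begin{equation}\label{e:main}
g_{L,W}(\eps)\le\frac CW\Big[\exp\big(-c(\Delta/|\eps|)^{1/9}\big)+W^{-c}\Big].
\end{equation}
\end{theorem}

Integrating, and measuring energies in units of $\Delta$ and lengths in units of $1/\Delta$, we obtain the following.

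\begin{corollary}\label{cor:main}
For every $\delta\in(0,1]$,
\begin{equation}\label{e:cor}
\limsup_{W\to\infty}\ \limsup_{L\to\infty}\ \frac1{(L\Delta)^3}\,\E\,\#\{x\in\Lambda:|\eps_x|\le\delta\Delta\}\le Ce^{-c\delta^{-1/9}}.
\end{equation}
\end{corollary}

According to \eqref{e:ES}, the left-hand side of \eqref{e:cor} would be asymptotic to $\frac2\pi\delta^3$ as $\delta\to0$. The corollary excludes this and every other power law. At finite $W$, the theorem shows that $g_{L,W}(\eps)\ll\eps^2$ throughout the range $W^{-c/2}\Delta\ll|\eps|\ll\Delta$. We are not aware of an earlier proof of a bound below the quadratic law for this model.

These results establish the hard gap in the scaling limit, but not all of the prediction. The exponent $1/9$ is smaller than the predicted ones. Because of the term $W^{-c}$, the behaviour as $\eps\to0$ at fixed $W$ remains open. The results also make no claim about the energies of electrons dressed by their polarisation, which are the ones relevant to hopping transport.

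\subsection{Outline of the paper}

In Section~\ref{sec:dipoles} we condition on the ground state, which makes the law of the disorder log-concave. We then deduce Theorem~\ref{thm:main} from three propositions on dipoles. Section~\ref{sec:apriori} contains a priori estimates. The main step is in Section~\ref{sec:comparison}, where conditional probabilities are compared, on the exponential scale, with determinants. The three propositions are proved in Section~\ref{sec:proofs}.

The physical mechanism is that of \cite{Efros}. The constraints imposed on the disorder by a given ground state have been much used for spin glasses, see for example \cite{AD}. The determinants come from a model of metallic grains with random offset charges, of the kind considered in \cite{ZS}. We also split an external field into compactly supported pieces, each smooth on its own scale. This is a device from renormalisation theory, used in this form in \cite{BPR}.

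\subsection{Notation}

We write $(f,g)=\sum_{x\in\Lambda}f(x)g(x)$ and $|f|^2=(f,f)$. Constants $c,C$ are absolute, $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. We set
\[
\sigma=W/\sqrt{2\pi},\qquad \cN=NW^{-3/2},
\]
so that $\varphi_x$ has variance $\sigma^2$. Relative entropy is denoted by $H(\cdot|\cdot)$, and $\E_0$ is the expectation over a uniform $s\in\{\pm1\}^\Lambda$. We use four standard facts.
\begin{itemize}
\item[(P)] If $\mu$ has a log-concave density, the $\ell_k$ are affine and $b_k\in\R$, then $t\mapsto\mu(\ell_k\ge tb_k\ \forall k)$ is log-concave. This follows from Pr\'ekopa's theorem on marginals \cite{Prekopa}.
\item[(E)] $\int X\,d\mu\le H(\mu|\mu')+\log\int e^X\,d\mu'$.
\item[(HW)] If $M$ is symmetric with zero diagonal and operator norm at most $c$, then $\log\E_0e^{(s,Ms)}\le C\sum_{x,y}M_{xy}^2$. See the proof of the Hanson--Wright inequality in \cite{RV}.
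\item[(BD)] If $X(s)$ changes by at most $b$ when one sign is flipped, then $\log\E_0e^{X-\E_0X}\le Nb^2$, see \cite{McD}.
\end{itemize}

\section{Soft dipoles}\label{sec:dipoles}

Given $(\varphi_y)_{y\ne x}$, the map $\varphi_x\mapsto\eps_x$ is a translation on each of two half-lines, and $\eps_x$ has opposite signs on them. Hence
\begin{equation}\label{e:trivial}
g_{L,W}\le1/W,
\end{equation}
and we may assume from now on that $W$ is large.

\subsection{Conditioning on the ground state}

We encode the ground state by $s=-2q\in\{\pm1\}^\Lambda$ and put $e_x=s_x\eps_x$. Flipping the sites of $S\subset\Lambda$ adds the charge $n_S=s1_S$ and changes the energy by
\begin{equation}
E_S=\sum_{x\in S}e_x+\tfrac12(n_S,Qn_S).
\end{equation}
So a given $s$ is the ground state exactly when $e$ belongs to the convex polyhedron
\[
\cC_s=\{e:E_S\ge0\text{ for all }S\subset\Lambda\}\subset[0,\infty)^\Lambda .
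\]
For fixed $s$ we have $e_x=s_x\varphi_x+\sigma u_x$, where
\begin{equation}
u_x=-s_x(Qs)_x/(2\sigma).
\end{equation}
Let $\nu_{s,x}$ be the Gaussian law with mean $\sigma u_x$ and variance $\sigma^2$, conditioned on $[0,\infty)$, and let $\nu_s=\bigotimes_x\nu_{s,x}$. The law of $e$ given $s$ is the log-concave measure
\begin{equation}
\P_s=\nu_s(\,\cdot\,|\,\cC_s).
\end{equation}
Only sites of bounded energy matter for the conditioning, by the next lemma, which is proved in Section~\ref{sec:max}.

\begin{lemma}\label{lem:soft}
There is an absolute constant $K\ge1$ with the following property. Let $e\in[0,\infty)^\Lambda$ and $\|f\|_\infty\le4$. If $E_S+(f,n_S)\ge0$ for all $S\subset\{x:e_x\le K\}$, then this holds for all $S\subset\Lambda$.
\end{lemma}

We call $x$ \emph{soft} if $e_x\le K$. By the lemma, a point of $\cC_s$ stays in $\cC_s$ when some of its coordinates are replaced by arbitrary values above $K$. For $0\le t\le K$, the density $\pi_x$ of $\nu_{s,x}$ satisfies the elementary bounds
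\begin{align}
\pi_x(t)/\nu_{s,x}[t,\infty)&\lesssim(1+|u_x|)/W,\label{e:hazard}\\
\pi_x(t)\asymp1/W,\qquad|\pi_x(t)-2/W|&\lesssim|u_x|/W+W^{-2}\qquad\text{if }|u_x|\le1.\label{e:flat}
\end{align}

The energy gained by relaxing in an additional potential $f$ is
\begin{equation}
G(f)=\max_{S\subset\Lambda}\big[-E_S-(f,n_S)\big]\ge0,
\end{equation}
which is convex in $f$. Similarly, the energy gained by relaxing after a flip of $x$ is
\begin{equation}\label{e:ax}
a_x=\max_{S\not\ni x}\big[-E_S-s_x(Qn_S)_x\big]\ge0 .
\end{equation}
Under $\P_s$, given the other coordinates, $e_x$ has the law $\nu_{s,x}$ conditioned on $e_x\ge a_x$. We must therefore show that $a_x$ is rarely small.

\subsection{Strategy}

Two sites $i,j$ at distance of order $p$ with $s_i=-s_j$ form a dipole. Its interaction with a charge at distance $R$ is of order $\kappa\asymp p/R^2$. If $a_x\le\kappa$, then no favourably oriented dipole at distance $R$ from $x$ has excitation energy below $\kappa$. Suppose that, with $\P_s$-probability at least $c$, one of these dipoles has energy below some $\omega\ll\kappa$. Then (P) gives $\P_s(a_x\le\kappa)\le e^{-c\kappa/\omega}$, without any independence between the dipoles.

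A dipole can have such a low energy only if its own potential causes almost no relaxation. We must prove this for all $s$ outside a set whose probability is as small as the final bound. For the far part of the potential, an average over $s$ suffices. For the near part, we estimate the $\P_s$-probability that many prescribed dipoles simultaneously cause no relaxation. Log-concavity converts this into a bound for each dipole, apart from a few exceptions.

\subsection{Multiscale decomposition of the dipole potential}

Let $v(x)=1/|x|$, with the convention $v(0)=0$ on the lattice. Fix a smooth radial probability density $\rho$ supported in the unit ball, and let $\rho_t=t^{-3}\rho(\cdot/t)$. With $r=c_0\sqrt W$, where $c_0$ is fixed in Lemma~\ref{lem:entropy}, set
\[
v_0=\rho_r*\rho_r*v,\qquad v_k=\rho_{2^kr}*v_0\quad(k\ge1).
\]
By Newton's theorem, $0\le v_k(x)\le1/|x|$, with equality on the right for $|x|\ge2^{k+2}r$. Moreover,
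\begin{equation}\label{e:vk}
|\nabla^lv_k(x)|\lesssim(2^kr+|x|)^{-1-l},\qquad l=0,1,2.
\end{equation}

The number of scales is an integer $m$ with $m_0\le m\le\frac1{30}\log_2W$. The remaining parameters are
\begin{equation}\label{e:param}
\lambda=\frac{c_1}m,\quad p=\lfloor\lambda\sqrt W\rfloor,\quad R=m^5p,\quad\tau=\frac1{48p},\quad\omega=\frac{W^2}{R^3p^2}\asymp m^{-10}\Delta .
\end{equation}
The small constant $c_1$ is fixed in Section~\ref{sec:near}, and $m_0$ is then taken large. In particular $p\le r$.

Partition $\Z^3$ into \emph{boxes} of side $R$, and each box into \emph{cubes} of side $p$. Only boxes contained in $\Lambda$ are counted below. A \emph{dipole} is an ordered pair $\gamma=(i,j)$ of distinct sites of $\Lambda$ with $|i-j|\le12p$. For a function $F$, write $F^\gamma=F(\cdot-i)-F(\cdot-j)$. The near and far potentials are
\begin{equation}
f_\gamma=2(v-v_m)^\gamma,\qquad h_\gamma=2v_m^\gamma,\qquad\text{so that}\quad v^\gamma=\tfrac12(f_\gamma+h_\gamma).
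\end{equation}
From \eqref{e:vk},
\begin{equation}\label{e:norms}
\|f_\gamma\|_\infty\le4,\qquad|f_\gamma|^2\lesssim p,\qquad|h_\gamma|^2\lesssim p^2/(2^mr).
\end{equation}

The following properties depend only on $s$.
\begin{itemize}
\item A site $x$ is \emph{usable} if $|u_x|\le1$ and $\P_s(a_x>\tau)\le\frac1{10}$.
\item A cube is \emph{rich} if it contains at least $p^3/8$ usable sites of each sign. A box is \emph{rich} if at least nine tenths of its cubes are rich.
\item A dipole $\gamma$ is \emph{stable} if $\P_s\big(G(\pm f_\gamma)>0,\ |(f_\gamma,\varphi)|\le\sigma^2/2\big)\le\frac1{10}$ for each choice of sign.
\end{itemize}

\begin{proposition}\label{prop:rich}
The expected number of boxes that are not rich is at most $CNR^{-3}W^{-1/5}$.
\end{proposition}

\begin{proposition}\label{prop:near}
The expected number of boxes that contain an unstable dipole is at most $CNR^{-3}8^mW^{-1/5}$.
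\end{proposition}

\begin{proposition}\label{prop:far}
Let $F_\gamma=\{\max_\pm G(\pm h_\gamma)>\omega\}\cup\{|(f_\gamma,\varphi)|>\sigma^2/2\}$. Then
\[
\sum_\gamma\P(F_\gamma)\lesssim Np^3m^82^{-m/2}.
\]
\end{proposition}

\subsection{Conclusion of the argument}

Call a box \emph{good} if it is rich, all dipoles in it are stable, and the sum of $\P_s(F_\gamma)$ over these dipoles is at most $R^3p^3/256$. Let $B(x)$ be the box containing $x+(10R,0,0)$. The three propositions, Markov's inequality, and the bounds $8^m\le W^{1/10}$ and $L\ge W$ give
\begin{equation}\label{e:bad}
\frac1N\sum_{x\in\Lambda}\P\big(B(x)\not\subset\Lambda\text{ or }B(x)\text{ is not good}\big)\lesssim W^{-1/10}+m^82^{-m/2}\lesssim e^{-cm}.
\end{equation}

\begin{lemma}\label{lem:good}
There is $\kappa\asymp m^{-9}\Delta$ such that $\P_s(a_x\le\kappa)\le e^{-cm}$ whenever $B(x)\subset\Lambda$ is good.
\end{lemma}

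\begin{proof}
Let $\cG$ be the set of pairs $(i,j)$ of usable sites with $s_i=-s_x$ and $s_j=s_x$, such that $i\in P$ and $j\in P+(10p,0,0)$ for two rich cubes of $B(x)$. Then $9p\le|i-j|\le12p$ and $R^3p^3/128\le|\cG|\le R^3p^3$. For $\gamma=(i,j)\in\cG$ put
\[
b_\gamma=E_{\{i,j\}}=e_i+e_j-1/|i-j| .
\]
For $z$ on the segment from $i$ to $j$, we have $(z-x)\cdot(j-i)\ge79Rp$ and $|z-x|\le12R$. Hence
\[
1/|i-x|-1/|j-x|\ge2\kappa\qquad\text{with}\quad\kappa=cp/R^2\asymp m^{-9}\Delta .
\]
Taking $S=\{i,j\}$ in \eqref{e:ax} gives $a_x\ge2\kappa-b_\gamma$. Therefore
\begin{equation}\label{e:incl}
\{a_x\le\kappa\}\subset\{b_\gamma\ge\kappa\text{ for all }\gamma\in\cG\}.
\end{equation}
We estimate the first two moments of $X=\#\{\gamma\in\cG:b_\gamma<\omega\}$.

\emph{First moment.} Fix $\gamma=(i,j)\in\cG$ and all coordinates other than $e_i,e_j$. The constraints on these two take the form
\[
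e_i\ge a_i',\qquad e_j\ge a_j',\qquad b_\gamma\ge a'_\gamma .
\]
The right-hand sides are maxima over sets $S$ avoiding $i$ and $j$. They satisfy $a_i'\le a_i$, $a_j'\le a_j$ and
\[
a_\gamma'\le G(s_iv^\gamma)\le\tfrac12G(s_if_\gamma)+\tfrac12G(s_ih_\gamma).
\]
So the event $\{a_i'\le\tau,\ a_j'\le\tau,\ a_\gamma'\le\omega/2\}$ has $\P_s$-probability at least $\frac7{10}-\P_s(F_\gamma)$. On this event the whole region $\{\tau\le e_i\le2\tau,\ \omega/2\le b_\gamma<\omega\}$ is allowed, because $1/|i-j|\ge4\tau$. The conditional density there is at least $c/W^2$ by \eqref{e:flat}. Since $\sum_{\cG}\P_s(F_\gamma)\le|\cG|/2$, we get
\[
\E_sX\gtrsim|\cG|\,\tau\omega/W^2\gtrsim1 .
\]

\emph{Second moment.} Given the other coordinates, any $l\le4$ usable coordinates have joint density at most $CW^{-l}$ on $[0,K]^l$. Indeed, all of $(K,\infty)^l$ is allowed, and this set has $\nu_s$-probability at least $\frac12$. The strip $\{e_i,e_j\ge0,\ 0\le b_\gamma<\omega\}$ has area $O(\omega/p)$. Summing separately over equal dipoles, disjoint dipoles and dipoles sharing one site,
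\[
\E_sX^2\lesssim\frac{|\cG|\omega}{pW^2}+\Big(\frac{|\cG|\omega}{pW^2}\Big)^2+\frac{|\cG|p^3\omega^2}{pW^3}\lesssim1+\frac{p^3\omega}W\lesssim1 .
\]

It follows that $\P_s(X\ge1)\ge c$. By (P), the function $t\mapsto\P_s(b_\gamma\ge t\ \forall\gamma\in\cG)$ is log-concave. It equals $1$ at $t=0$ and is at most $1-c$ at $t=\omega$. Since $\kappa/\omega\asymp m$, it is at most $(1-c)^{\kappa/\omega}\le e^{-c'm}$ at $t=\kappa$. Now use \eqref{e:incl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{e:hazard}, the density of $e_x=|\eps_x|$ at a point $t\le\kappa$, given $s$ and the other coordinates, is at most $CW^{-1}(1+|u_x|)1_{a_x\le\kappa}$. Lemma~\ref{lem:entropy} below gives $\E\sum_x|u_x|1_{|u_x|>1}\lesssim\cN$. With \eqref{e:bad} and Lemma~\ref{lem:good}, we obtain
\[
Wg_{L,W}(\eps)\lesssim e^{-cm}+W^{-3/2}\qquad\text{for almost all }|\eps|\le cm^{-9}\Delta .
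\]
Given $\eps$, choose the largest integer $m\le\frac1{30}\log_2W$ with $|\eps|\le cm^{-9}\Delta$. If $m\ge m_0$, this proves \eqref{e:main}. If there is no such $m\ge m_0$, then \eqref{e:main} follows from \eqref{e:trivial} after increasing $C$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

\subsection{Entropy of the ground state}

Let $D$ be the relative entropy of the law of $s$ with respect to the uniform law. Put $\psi(u)=\min\{u^2,|u|\}$, and define the long-range energy
\begin{equation}\label{e:J}
J(s)=\sum_{x,y\in\Lambda}s_xs_yv_0(x-y)=\frac1{4\pi}\int_{\R^3}|\nabla\Psi_s|^2,\qquad\Psi_s=\sum_{x\in\Lambda}s_x(\rho_r*v)(\cdot-x).
\end{equation}

\begin{lemma}\label{lem:entropy}
If $c_0$ is small enough, then $D+\E\sum_x\psi(u_x)+W^{-1}\E J(s)\lesssim\cN$. In particular $\E\sum_x|u_x|\lesssim NW^{-3/4}$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the standard Gaussian distribution function. Keeping only the constraints $e_x\ge0$, a given $s$ is the ground state with probability at most $\prod_x\Phi(u_x)$. The function $\log\Phi$ is concave, with negative second derivative at $0$, so
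\[
\log(2\Phi(u))\le\sqrt{2/\pi}\,u-c\psi(u).
\]
Since $\sqrt{2/\pi}\sum_xu_x=-(s,Qs)/W$, this gives
\begin{equation}\label{e:ent}
D+c\,\E\sum_x\psi(u_x)+W^{-1}\E(s,Qs)\le0 .
\end{equation}

Write $(s,Qs)=J(s)-Nv_0(0)+(s,Ms)$, where $M_{xy}=(v-v_0)(x-y)1_{x\ne y}$. We have $0\le M_{xy}\le Q_{xy}1_{|x-y|\le4r}$. So $M$ has operator norm $O(r^2)$, and $\sum_{x,y}M_{xy}^2\lesssim Nr$. For $c_0$ small, (HW) applies to $-2M/W$, and (E) yields
\[
-2W^{-1}\E(s,Ms)\le D+CNr/W^2 .
\]
Inserting this and $v_0(0)\lesssim1/r$ into \eqref{e:ent} proves the first claim. The second follows from $|u|\le\psi(u)+\psi(u)^{1/2}$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A maximum principle}\label{sec:max}

For $n\in\R^\Lambda$, spread each charge $n_x$ uniformly over the sphere of radius $\frac14$ around $x$, and let $V_n:\R^3\to\R$ be the resulting potential. By Newton's theorem,
\begin{equation}\label{e:newton}
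V_n(x)=(Qn)_x+4n_x\quad(x\in\Lambda),\qquad\frac1{4\pi}\int|\nabla V_n|^2=(n,Qn)+4|n|^2 .
\end{equation}

\begin{lemma}\label{lem:max}
There is $C_0$ such that if $n_x(Qn)_x\le0$ for all $x$, then $\|Qn\|_\infty\le C_0\|n\|_\infty$.
\end{lemma}

\begin{proof}
Let $T=\max|V_n|$. Replacing $n$ by $-n$ if necessary, we may assume that $T=\max V_n>0$. The potential is continuous, vanishes at infinity, and is subharmonic away from the positively charged spheres. Its maximum is therefore attained at a point $z$ of the sphere around some $x$ with $n_x>0$.

The potential $V'$ of the other spheres is harmonic in the ball of radius $\frac34$ around $x$. It satisfies $V'\le T$ and $V'(x)=(Qn)_x\le0$. Harnack's inequality gives
\[
4n_x=T-V'(z)\ge c\,(T-V'(x))\ge cT .
\]
The claim follows from \eqref{e:newton}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
Take $K=C_0+4$ and $e'_x=e_x+s_xf(x)$. Then $e'_x\ge0$ at soft sites, by the hypothesis for $S=\{x\}$, and $e'_x>C_0$ at all other sites. Let $S$ minimise $E_S+(f,n_S)$. Removing a site $x$ from $S$ cannot lower this quantity, so $s_x(Qn_S)_x\le-e_x'\le0$ for $x\in S$. By Lemma~\ref{lem:max}, $e_x'\le C_0$ on $S$. Thus $S$ consists of soft sites, and the minimum is nonnegative.
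\end{proof}

\subsection{An energy estimate}

Let $A=W\operatorname{id}+Q$, and for $U\subset\R^3$ define
\[
\mathcal E_U(n)=\frac1{4\pi}\int_U|\nabla V_n|^2+(W-4)\sum_{x\in U\cap\Lambda}n_x^2 .
\]
Then $\mathcal E_{\R^3}(n)=(n,An)$ by \eqref{e:newton}. In particular $A\ge W/2$.

Let $f\in C^1(\R^3)$ have compact support, or be a translate of $v_0$, and set
\[
[f]^2=\sum_{x\in\Z^3}\ \sup_{|z-x|\le1}|\nabla f(z)|^2 .
\]
If $\bar f(x)$ is the average of $f$ over the sphere around $x$, then $(\bar f,n)=\frac1{4\pi}\int\nabla f\cdot\nabla V_n$ and $|f-\bar f|\le[f]$. Hence, whenever $U$ contains the $1$-neighbourhood of the support of $f$,
\begin{equation}\label{e:energy}
(f,n)^2\lesssim[f]^2\,\mathcal E_U(n),\qquad\text{and so}\qquad(f,A^{-1}f)\lesssim[f]^2 .
\end{equation}

As a first application, we show that
\begin{equation}\label{e:diag}
W(A^{-1})_{xx}\le1+CW^{-3/2}.
\end{equation}
Let $n_x=0$ and split $v=(v-v_0)+v_0$. The first part has squared $\ell^2$-norm $O(r)$, and $[v_0]^2\lesssim1/r$. So $(Qn)_x^2\lesssim(r/W+1/r)(n,An)\lesssim W^{-1/2}(n,An)$. Now \eqref{e:diag} follows from
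\[
1/(A^{-1})_{xx}=W+\min_{n:\,n_x=0}\big[2(Qn)_x+(n,An)\big]\ge W-CW^{-1/2}.
\]

\section{Comparison with a periodic model}\label{sec:comparison}

\subsection{Hereditary events}

The \emph{soft configuration} is $\xi=(\xi_x)_{x\in\Lambda}$, where $\xi_x=(s_x,e_x)$ if $x$ is soft and $\xi_x=\varnothing$ otherwise. A nonempty event for $\xi$ is \emph{hereditary} if it is preserved when any $\xi_x$ is replaced by $\varnothing$. We need two families of such events.

If $B$ is a union of boxes, let
\[
\cD_B=\{E_S\ge0\text{ for all sets $S$ of soft sites in }\Lambda\setminus B\},\qquad\cD=\cD_\emptyset .
\]
By Lemma~\ref{lem:soft}, $\P_s=\nu_s(\cdot|\cD)$.

For a dipole $\gamma=(i,j)$, let $U_\gamma$ be the ball of radius $2^{m+3}r$ around $i$. A set $I$ of dipoles is \emph{separated} if the balls $U_\gamma$, $\gamma\in I$, are disjoint. For such $I$, let
\[
\cD^I=\Big\{E_S\ge\sum_{\gamma\in I}|(f_\gamma,n_S)|\text{ for all sets $S$ of soft sites}\Big\}.
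\]
The $f_\gamma$, $\gamma\in I$, have disjoint supports. Lemma~\ref{lem:soft} therefore applies to each sum $\sum_{\gamma\in I}\pm f_\gamma$, and shows that on $\cD^I$ the defining inequality holds for all $S\subset\Lambda$.

Let $\mathfrak F$ be the collection of all $\cD_B$ and $\cD^I$. A separated set has at most one dipole starting in any given region of diameter $r$. Hence $\log|\mathfrak F|\lesssim\cN\log W$.

Let $\nu$ be the law under which all $s_x$ and $e_x$ are independent, with $s_x$ uniform on $\{\pm1\}$ and $e_x$ uniform on $[0,W/2]$. Define
\[
\Err(s)=\max_{\mathcal A\in\mathfrak F}\big|\log\nu_s(\mathcal A)-\log\nu(\mathcal A)\big| .
\]
The maximum will allow us to choose $B$ and $I$ depending on $s$.

\begin{proposition}\label{prop:err}
$\E\Err(s)\lesssim\cN W^{-1/5}$.
\end{proposition}

\begin{proof}
Consider a product measure for $\xi$ and a hereditary event $\mathcal A$. The conditional probability $F(\xi_x)$ of $\mathcal A$ given $\xi_x$ satisfies $0\le F\le F(\varnothing)$. So for any two laws $\alpha,\alpha'$ of $\xi_x$,
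\begin{equation}\label{e:replace}
\frac{\alpha(F)}{\alpha'(F)}\le\min\Big\{\frac1{\alpha'(\varnothing)},\ 1+\frac{\|\alpha-\alpha'\|_{\rm TV}}{\alpha'(\varnothing)}\Big\}.
\end{equation}

Let $X_{\mathcal A}(s)=\log\nu(\mathcal A\,|\,s)$. We pass from $\nu_s$ to $\nu(\cdot|s)$ one site at a time. If $|u_x|\le1$, we use \eqref{e:flat} and the second bound in \eqref{e:replace}. If $|u_x|>1$, we use the first bound, noting that $-\log\nu_{s,x}(K,\infty)\lesssim|u_x|/W$ by \eqref{e:hazard}. This gives
\[
\max_{\mathcal A\in\mathfrak F}|\log\nu_s(\mathcal A)-X_{\mathcal A}(s)|\lesssim\sum_x\big(|u_x|/W+W^{-2}\big).
\]
By Lemma~\ref{lem:entropy}, the right-hand side has expectation $O(\cN W^{-1/4})$.

By \eqref{e:replace}, $X_{\mathcal A}$ changes by $O(1/W)$ when one sign is flipped. Thus (BD) gives
\[
\log\E_0e^{\theta(X_{\mathcal A}-\E_0X_{\mathcal A})}\lesssim\theta^2N/W^2\qquad(\theta\in\R).
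\]
Since $\nu(\mathcal A)=\E_0e^{X_{\mathcal A}}$, the case $\theta=1$ and Jensen's inequality show that $|\log\nu(\mathcal A)-\E_0X_{\mathcal A}|\lesssim\cN W^{-1/2}$. Finally, by (E) and Lemma~\ref{lem:entropy},
\[
\E\max_{\mathcal A\in\mathfrak F}|X_{\mathcal A}-\E_0X_{\mathcal A}|\le\inf_{\theta>0}\frac{D+\log(2|\mathfrak F|)+C\theta^2N/W^2}\theta\lesssim\cN W^{-1/4}\sqrt{\log W}.\qedhere
\]
\end{proof}

\subsection{Volumes of Voronoi cells}

For a positive definite matrix $A'$, let
\[
\mathcal V(A')=\{y\in\R^\Lambda:(y,n)+\tfrac12(n,A'n)\ge0\text{ for all }n\in\Z^\Lambda\}.
\]
This is the image under $A'$ of the Voronoi cell of $\Z^\Lambda$ in the norm $(z,A'z)^{1/2}$. The integer translates of that cell tile $\R^\Lambda$, so $\mathcal V(A')$ has volume $\det A'$.

\begin{lemma}\label{lem:det}
\textup{(i)} $\nu(\cD_B)=\det(A_{\Lambda\setminus B}/W)$, where $A_{\Lambda\setminus B}$ is the principal submatrix on $\Lambda\setminus B$.

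\textup{(ii)} Suppose that $0\le Y\le A/2$ and $\frac12(n,Yn)\ge\sum_{\gamma\in I}|(f_\gamma,n)|$ for all $n\in\Z^\Lambda$. Then
\[
\log\frac{\nu(\cD)}{\nu(\cD^I)}\le2\operatorname{tr}(A^{-1}Y).
\]
\end{lemma}

\begin{proof}
Under $\nu$, the vector $y_x=s_x(e_x-W/2)$ is uniform on $[-W/2,W/2]^\Lambda$, and
\[
E_S=(y,n_S)+\tfrac12(n_S,An_S).
\]
Taking $n=\pm1_{\{x\}}$ shows that $\mathcal V(A)$ and $\mathcal V(A-Y)$ lie in $[-W/2,W/2]^\Lambda$. Hence $\mathcal V(A)\subset\cD$ and $\mathcal V(A-Y)\subset\cD^I$.

Conversely, let $y\in\cD$, and let $n\in\Z^\Lambda$ minimise $(y,n)+\frac12(n,An)$. Suppose that $n_x\ne0$ has sign $\eta$. Comparing with $n-\eta1_{\{x\}}$ gives
\[
-\eta(Qn)_x\ge(W/2+\eta y_x)+W(|n_x|-1)\ge0 .
\]
By Lemma~\ref{lem:max}, the left-hand side is at most $C_0\|n\|_\infty$. For $W>2C_0$, this first forces $\|n\|_\infty\le1$. It then forces $n_x=s_x$ and $e_x\le C_0$ whenever $n_x\ne0$. So $n=n_S$ for a set $S$ of soft sites, and the minimum is nonnegative. Thus $\cD=\mathcal V(A)$.

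This proves (i) for $B=\emptyset$, and the same argument applies to $\Lambda\setminus B$. For (ii), we now have
\[
\frac{\nu(\cD)}{\nu(\cD^I)}\le\frac{\det A}{\det(A-Y)},
\]
and it remains to apply $-\log(1-t)\le2t$ to the eigenvalues $t\in[0,\frac12]$ of $A^{-1}Y$.
\end{proof}

\subsection{From many dipoles to one}

If $\cC_s\cap\{E_S=0\}$ is a facet of $\cC_s$, let $\varrho_s(S)$ be $|S|^{-1/2}$ times the integral of the density of $\P_s$ over this facet. Otherwise let $\varrho_s(S)=0$. Define
\[
\mathcal M_s(f)=\sum_{S\subset\Lambda}\varrho_s(S)\,|(f,n_S)| .
\]

\begin{lemma}\label{lem:flux}
\textup{(i)} If $|f|\le\sigma$, then $\P_s\big(G(f)>0,\ |(f,\varphi)|\le\sigma^2/2\big)\le3\mathcal M_s(f)$.

\textup{(ii)} If $I$ is separated, then $\sum_{\gamma\in I}\mathcal M_s(f_\gamma)\le-\log\P_s(\cD^I)$.
\end{lemma}

\begin{proof}
(i) If $G(f)>0$, then the segment $e+t\,sf$, $t\in[0,1]$, leaves $\cC_s$ at a point $e'$ of some facet $\{E_S=0\}$. Here $sf$ is the pointwise product. The map $(e',t)\mapsto e'-t\,sf$ has Jacobian $|S|^{-1/2}|(f,n_S)|$. On the event in question, the ratio of the Gaussian densities at $e$ and $e'$ is
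\[
\exp\Big(\frac{t(f,\varphi)+t^2|f|^2/2}{\sigma^2}\Big)\le3 .
\]
Integrate over $e'$ and $t$, and sum over $S$.

(ii) Let $b(S)=\sum_{\gamma\in I}|(f_\gamma,n_S)|$ and $P(t)=\P_s(E_S\ge tb(S)\ \forall S)$. Then $P(0)=1$ and $P(1)=\P_s(\cD^I)$. Choose a compact subset of the relative interior of each facet. For small $t$, the inward prisms of heights $tb(S)|S|^{-1/2}$ over these sets are disjoint, lie in $\cC_s$, and violate the event defining $P(t)$. Exhausting the facets by such sets gives
\[
\liminf_{t\downarrow0}\frac{1-P(t)}t\ge\sum_S\varrho_s(S)b(S).
\]
By (P), $-\log P(1)\ge-t^{-1}\log P(t)\ge t^{-1}(1-P(t))$ for $0<t\le1$, and the claim follows.
\end{proof}

\section{Proofs of Propositions~\ref{prop:rich}--\ref{prop:far}}\label{sec:proofs}

\subsection{Usable sites}

\begin{proof}[Proof of Proposition~\ref{prop:rich}]
Call $x$ \emph{blocked} if $|u_x|\le1$ and $x$ is not usable. For such a site,
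\[
\P_s(e_x\le\tau)\le\P_s(a_x\le\tau)\,\nu_{s,x}[0,\tau]\le\tfrac9{10}\nu_{s,x}[0,\tau],
\]
and $\nu_{s,x}[0,\tau]\asymp\tau/W$. The relative entropy of a Bernoulli law of mean $a'\le a$ with respect to one of mean $a$ is at least $(a-a')^2/(2a)$. So the law of $e_x$ under $\P_s$ has relative entropy at least $c\tau/W$ with respect to $\nu_{s,x}$.

Let $B$ be a union of boxes. Under $\nu_s(\cdot|\cD_B)$, the variables $(e_x)_{x\in B}$ are independent with laws $\nu_{s,x}$. Relative entropy with respect to a product measure is superadditive, so
\[
\frac{c\tau}W\,\#\{x\in B\text{ blocked}\}\le H\big(\P_s\,\big|\,\nu_s(\cdot|\cD_B)\big)=\log\frac{\nu_s(\cD_B)}{\nu_s(\cD)}\le\log\frac{\nu(\cD_B)}{\nu(\cD)}+2\Err(s).
\]
By Lemma~\ref{lem:det}(i), Jacobi's identity, Hadamard's inequality and \eqref{e:diag},
\[
\frac{\nu(\cD_B)}{\nu(\cD)}=\det\big(W(A^{-1})_B\big)\le\prod_{x\in B}W(A^{-1})_{xx}\le e^{C|B|W^{-3/2}}.
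\]
Thus $B$ contains at most $Cm^{-1}(|B|+W^{3/2}\Err(s))$ blocked sites.

Take for $B$ the union of the boxes with at least $R^3/1000$ blocked sites. For $m_0$ large we obtain $|B|\le W^{3/2}\Err(s)$. So $\E|B|\lesssim NW^{-1/5}$ by Proposition~\ref{prop:err}.

The expected number of sites with $|u_x|>1$ is $O(\cN)$ by Lemma~\ref{lem:entropy}. Call a cube \emph{unbalanced} if one sign occurs at fewer than a quarter of its sites. For uniform $s$, cubes are unbalanced independently, with probability at most $2e^{-p^3/8}$. By (E), the expected volume of the unbalanced cubes is $O(D+N/p^3)=O(m^3\cN)$.

A box is rich if it has fewer than $R^3/1000$ sites of each of three kinds: blocked sites, sites with $|u_x|>1$, and sites in unbalanced cubes. Markov's inequality completes the proof.
\end{proof}

\subsection{The near potential}\label{sec:near}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
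Until $c_1$ is chosen below, constants do not depend on it. For a dipole $\gamma$, write
\[
f_\gamma=2\sum_{k=0}^mw_k,\qquad w_0=(v-v_0)^\gamma,\qquad w_k=(v_{k-1}-v_k)^\gamma\quad(k\ge1).
\]
Each $w_k$ is supported in a ball $Z_k$ of radius $O(2^kr)$ whose $1$-neighbourhood lies in $U_\gamma$. By \eqref{e:vk},
\begin{equation}\label{e:wk}
\sum_x|w_0(x)|\lesssim p^2+pr\lesssim\lambda W,\qquad[w_k]^2\lesssim\frac{p^2}{(2^kr)^3}\quad(k\ge1).
\end{equation}

Set $\alpha_k=(2^kr)^3/(\lambda W)$. If $n\in\Z^\Lambda$, then either $(w_k,n)=0$ or $\sum_{x\in Z_k}n_x^2\ge1$. Therefore
\[
|(w_0,n)|\le\sum_x|w_0(x)|\,n_x^2,\qquad|(w_k,n)|\le\alpha_k(w_k,n)^2+\alpha_k^{-1}\sum_{x\in Z_k}n_x^2 .
\]
Define the matrix $Y_\gamma\ge0$ by
\[
(n,Y_\gamma n)=4\sum_x|w_0(x)|\,n_x^2+4\sum_{k=1}^m\Big[\alpha_k(w_k,n)^2+\alpha_k^{-1}\sum_{x\in Z_k}n_x^2\Big],
\]
so that $\frac12(n,Y_\gamma n)\ge|(f_\gamma,n)|$ on $\Z^\Lambda$.

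We have $\alpha_k[w_k]^2\lesssim\lambda$ and $\alpha_k^{-1}|Z_k\cap\Z^3|\lesssim\lambda W$. Using \eqref{e:energy}, \eqref{e:wk} and $A\ge W/2$, each scale therefore contributes $O(\lambda)$, and
\[
\operatorname{tr}(A^{-1}Y_\gamma)\lesssim\lambda m=c_1,\qquad(n,Y_\gamma n)\lesssim(c_1+W^{-1})\,\mathcal E_{U_\gamma}(n)\quad(n\in\R^\Lambda).
\]
Fix $c_1$ so small that $\operatorname{tr}(A^{-1}Y_\gamma)\le\frac1{120}$ and, for large $W$, $(n,Y_\gamma n)\le\frac12\mathcal E_{U_\gamma}(n)$.

If $I$ is separated, then $Y=\sum_{\gamma\in I}Y_\gamma\le A/2$, since the balls $U_\gamma$ are disjoint. Lemmas~\ref{lem:flux}(ii) and~\ref{lem:det}(ii) give, for every $s$ and every separated $I$,
\begin{equation}\label{e:key}
\sum_{\gamma\in I}\mathcal M_s(f_\gamma)\le\log\frac{\nu_s(\cD)}{\nu_s(\cD^I)}\le\frac{|I|}{60}+2\Err(s).
\end{equation}

By Lemma~\ref{lem:flux}(i) and \eqref{e:norms}, an unstable dipole has $\mathcal M_s(f_\gamma)>\frac1{30}$. Let $I$ be a maximal separated set of unstable dipoles. Then \eqref{e:key} gives $|I|\le120\Err(s)$. By maximality, every unstable dipole lies within distance $O(2^mr)$ of a member of $I$. Since $R\lesssim2^mr$, at most $C(2^mr/R)^3\Err(s)$ boxes contain an unstable dipole. Now apply Proposition~\ref{prop:err}.
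\end{proof}

\subsection{The far potential}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
Let $h$ be deterministic with $|h|\le\sigma$. The maximum defining $G(h)$ is attained by passing to the ground state for $\varphi+h$. Hence $G(h)\le(h,q(\varphi)-q(\varphi+h))$. The density of the law of $\varphi+h$ with respect to that of $\varphi$ has variance $e^{|h|^2/\sigma^2}-1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:CM}
\E G(h)\lesssim\frac{|h|}W\,\big(\E(h,s)^2\big)^{1/2}.
\end{equation}

Let $\chi=\rho_{2^mr}*\rho_r$, and recall $\Psi_s$ from \eqref{e:J}. For $\gamma=(i,i+z)$,
\[
(h_\gamma,s)=2(\chi*\Psi_s)(i)-2(\chi*\Psi_s)(i+z).
\]
Jensen's inequality gives
\[
(h_\gamma,s)^2\le4|z|^2\int_0^1(\chi*|\nabla\Psi_s|^2)(i+tz)\,dt .
\]
Since $\sum_{i\in\Z^3}\chi(i-y)\lesssim1$ uniformly in $y$, Lemma~\ref{lem:entropy} yields
\[
\sum_\gamma\E(h_\gamma,s)^2\lesssim p^5\,\E J(s)\lesssim Np^5W^{-1/2}.
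\]

There are $O(Np^3)$ dipoles. By \eqref{e:CM}, \eqref{e:norms} and the Cauchy--Schwarz inequality,
\[
\sum_\gamma\E G(\pm h_\gamma)\lesssim Np^3\cdot\frac p{W(2^mr)^{1/2}}\cdot pW^{-1/4}\lesssim Np^3m^{-2}2^{-m/2}\Delta .
\]
As $\omega\asymp m^{-10}\Delta$, Markov's inequality gives the required bound for the first event in $F_\gamma$. The second event has probability at most $2e^{-cW^2/p}\lesssim2^{-m}$, by \eqref{e:norms} and the Gaussian tail bound.
\end{proof}

\end{document}
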